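\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,hyperref}
\usepackage[margin=2cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\par\smallskip\noindent$\blacktriangleright$ \textit{#1 :}}
\title{Filamentation of arbitrarily shallow waves\\ on monotone zonal vortex caps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Simulations going back to Dritschel (1988) indicate that shallow waves on a stable vorticity interface steepen, overturn and form filaments. We prove that this happens for the Euler equations. Every monotone zonal vortex cap on the rotating sphere, and the Rankine vortex in the plane, has smooth perturbations that are arbitrarily small in a fixed H\"older space $C^{1,\alpha}$ and whose interface overturns into any prescribed number of thin folds. The breaking time $T$ is comparable to the inverse square of the initial slope, and the slope grows like $(T-t)^{-1/2}$. The proof combines a self-similar cascade through the scales with an explicit solution of a limiting system, which produces a burst of strain.
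\end{abstract}
\tableofcontents

\section{Introduction}
This section first recalls the equations and what is known about the deformation of vorticity interfaces. It then fixes the class of solutions, and ends with the main theorem and an outline of its proof.

\subsection{The model and associated literature}
Let $(\theta,\varphi)$ be the co-latitude and longitude on the unit sphere $\mathbb{S}^2$, which rotates at speed $\gamma\in\R$, and let $x_3=\cos\theta$. The absolute vorticity $\zeta$ of an ideal fluid has zero mean and solves
\begin{equation}\label{euler}
\partial_t\zeta+u\cdot\nabla\zeta=0,\qquad u=\nabla^\perp\Delta^{-1}(\zeta+2\gamma x_3).
\end{equation}
Since $\Delta x_3=-2x_3$, the term in $\gamma$ only adds a rigid rotation about the polar axis. This affects none of our statements, so we take $\gamma=0$ in the proofs. If $\zeta$ is then a solution, so are
\begin{equation}\label{sym}
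\zeta(-t,\theta,-\varphi),\qquad-\zeta(t,\theta,-\varphi),\qquad c\,\zeta(ct,\theta,\varphi)\quad(c>0).
\end{equation}

Monotone zonal flows are stable in $L^1$ \cite{CM}, as is the Rankine vortex \cite{SV}, and smooth planar patches stay smooth \cite{BC,Che}. None of this controls the shape of an interface. Dritschel \cite{D88} observed numerically that waves of small slope on a circular or straight interface oscillate for a long time, steepen, and finally fold into filaments. He derived a cubic amplitude equation for the steepening stage, see also \cite{BH,CDG}. Dritschel, Constantin and Germain \cite{DCG} give numerical evidence that the slope grows like $(T-t)^{-1/2}$, with $T$ proportional to the inverse square of the initial amplitude. They conjecture that almost all initial conditions behave in this way.

The published rigorous results lie on either side of this phenomenon. On one side, waves of size $\varepsilon$ remain shallow for times of order $\varepsilon^{-2}$, both for the Burgers--Hilbert model \cite{HI} and for Euler fronts \cite{HMSZ}. Some remain shallow forever \cite{BHM,GHR}. The model forms shocks from steep data \cite{Yang}, but it describes the Euler equations only while the slope is small.

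On the other side, the perimeter is known to grow when a strong deformation is built into the initial datum. This was proved on finite time intervals by Choi and Jeong \cite{CJ} in the plane, and by Marin and Roulley \cite{MR} near monotone zonal caps. It was proved for all times by Drivas, Elgindi and Jeong \cite{DEJ} and by Brownfield \cite{Bro}. In these works the initial boundary is far from a circle in $C^1$. For example, the data of \cite{MR} carry a bump of fixed height and vanishing area. The question that motivates \cite{MR} is the onset of filamentation: can an arbitrarily shallow wave overturn? To our knowledge it has remained open.

\subsection{Vortex cap solutions}
Fix $N\geqslant2$, co-latitudes $0<\theta_1<\dots<\theta_{N-1}<\pi$ and a strictly monotone sequence $\omega_1,\dots,\omega_N$ such that
$$\zeta_\star\triangleq\omega_N+\sum_{k=1}^{N-1}(\omega_k-\omega_{k+1})\mathbf 1_{U_k^\star},\qquad U_k^\star\triangleq\{\theta<\theta_k\},$$
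has zero mean. This stationary solution is called a \textit{monotone zonal cap}.

\begin{defin}[Admissible cap]
An admissible cap is obtained from $\zeta_\star$ by replacing the $U_k^\star$ with nested domains $U_k$ of the same areas, whose boundaries $\Gamma_k$ are disjoint $C^\infty$ Jordan curves separating the poles.
\end{defin}

The Yudovich solution transports the interfaces $\Gamma_k$. They obey the contour dynamics equations, which have the same form on $\mathbb S^2\subset\R^3$ as in the plane \cite[Sec.~2.1]{DCG}. As in \cite[Ch.~8]{MB}, they stay smooth as long as, for some $\alpha>0$, their $C^{1,\alpha}$ norms, their chord-arc constants and the inverses of their mutual distances stay bounded. Our estimates control these quantities, so we only prove a priori bounds.

Near a chosen parallel $\{\theta=\theta_{k_0}\}$ we use the Mercator coordinate
$$z\triangleq\varphi+\ii y,\qquad y\triangleq\log\frac{\tan(\theta_{k_0}/2)}{\tan(\theta/2)}\cdot$$
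It is conformal: the metric is $\mathtt m(y)|dz|^2$ with $\mathtt m=\sin^2\theta$.

\subsection{Main result and strategy of proof}
\begin{theo}\label{main}
\textbf{$($Filamentation of shallow waves$)$}\\
Let $\zeta_\star$ be a monotone zonal cap and $k_0\in\llbracket1,N-1\rrbracket$. There exist $\alpha\in(0,1)$ and $C\geqslant1$, depending only on $\zeta_\star$, with the following property. For every $h\in C_c^\infty((0,1);\R)$ and $\mu>0$ there exists $T_0>0$ such that, for every $\varepsilon>0$, one can find $T>T_0+\varepsilon^{-1}$ and an admissible cap solution of \eqref{euler} satisfying:
\begin{enumerate}[label=(\roman*)]
\item \textnormal{(Shallow datum)} Each $\Gamma_k(0)$ is a graph $\theta=\theta_k+f_k(\varphi)$, with $f_k\in C^\infty(\mathbb T)$ and $\|f_k\|_{C^{1,\alpha}}<\varepsilon$.
\item \textnormal{(Steepening)} For $0\leqslant t\leqslant T-T_0$, the curve $\Gamma_{k_0}(t)$ is a graph $\theta=\theta_{k_0}+f(t,\varphi)$, and
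$$\frac{C^{-1}}{\sqrt{T-t}}\leqslant\|\partial_\varphi f(t,\cdot)\|_{L^\infty}\leqslant\frac{C}{\sqrt{T-t}}\cdot$$
\item \textnormal{(Filamentation)} In the Mercator coordinate, up to a translation, a dilation and possibly the reflection $\varphi\mapsto-\varphi$, an arc of $\Gamma_{k_0}(T)$ is $\mu$-close in $C^1([0,1])$ to one of the two curves
$$a\mapsto\big(a\pm\tfrac\pi2h(a),\,h(a)\big).$$
\end{enumerate}
The same holds for the Rankine vortex in $\R^2$, with graphs in polar coordinates and with $z\mapsto e^{\ii z}$ as conformal chart.
\end{theo}

\begin{remark}
Some comments on this statement are in order.
\begin{enumerate}
\item Let $h$ oscillate $L$ times between $-2$ and $2$, and let $\mu$ be small. Then one meridian crosses $\Gamma_{k_0}(T)$ at least $L$ times, and the arc in (iii) is at least $L$ times longer than its chord. So the interface overturns and folds as often as we wish. In particular these steady states, which are stable in $L^1$, are unstable from $C^{1,\alpha}$ to $C^1$.
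\item Point (ii) gives $T\asymp\|f_{k_0}'\|_{L^\infty}^{-2}$. This law and the rate in (ii) are those reported in \cite{DCG}. Our similarity profile differs from the one computed there.
\item The data are smooth, but their smallness is measured in $C^{1,\alpha}$ with a small fixed $\alpha$. We do not obtain smallness in $C^k$ for large $k$, nor the genericity conjectured in \cite{DCG}. The filaments are microscopic at time $T$, and we do not follow them afterwards.
\end{enumerate}
\end{remark}

Here are the key steps. By \eqref{sym} we may reverse time. We thus start from a folded interface and show that it unfolds and becomes shallow. We study the curve at the distances $2^{-j}$ from one marked particle. In the variables of Lemma \ref{lem eq}, all larger scales act on a given scale through a single $2\times2$ matrix.

Let $x$ be a slow logarithmic scale variable, $S(x)$ the complex amplitude of the slope and $e^{\rho(x)}$ the stretching of the interface. Averaging over one linear period (Proposition \ref{prop period}) leads to
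\begin{equation}\label{averaged}
\partial_t\partial_xS=-2\,\partial_t\rho\,\partial_xS,\qquad\partial_x\partial_t\rho=(1+\Sigma^2)\Im(\overline S\,\partial_xS),
\end{equation}
where $\Sigma$ is the mean shear at the interface. Hence a given scale is stretched at a rate proportional to the area swept by $S$ at the larger scales. We construct a self-similar spiral solving \eqref{averaged} whose slope decays like $t^{-1/2}$. We then prove that the Euler flow follows it, and carries along any small enough structure placed at its center (Proposition \ref{prop cascade}).

Averaging cannot reach large slopes. On bounded time intervals we use instead a fully nonlinear limiting system. It has explicit solutions in which the tangent vector at the marked particle nearly vanishes at one instant (Lemma \ref{lem burst}). The resulting strain is so large that it flattens the folds before they can interact (Proposition \ref{prop comb}).

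Several ideas come from earlier work. Effective systems in a logarithmic scale variable were introduced for patches with corners by Elgindi and Jeong \cite{EJ} and by Elgindi and Jo \cite{EJo}. The rotation of the tangent by the Hilbert transform was exploited by Kiselev and Luo \cite{KL}. The use of a small H\"older exponent as a perturbation parameter is in the spirit of Elgindi \cite{Elg}. The amplification of each scale by the previous ones is in the spirit of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. The factor $1+\Sigma^2$ in \eqref{averaged} agrees with the amplitude equation of \cite{DCG}.

\medskip
\noindent\textbf{Plan of the paper :} Section \ref{sec prelim} contains the estimates that hold for general interfaces. Section \ref{sec proof} constructs the solutions of Theorem \ref{main}. Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ depend only on $\zeta_\star$. A dot denotes a time derivative.

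\section{Preliminary properties}\label{sec prelim}
We reduce the motion of one interface to a perturbed periodic front, write this equation scale by scale, and integrate it over one period of the linear waves.

\subsection{Reduction to a periodic front}
Parametrize $\Gamma_{k_0}(t)$ by fluid particles, $a\mapsto z(t,a)$, with $z(t,a+2\pi)=z(t,a)+2\pi$, and write $z'=\partial_az$. Let $J\triangleq\omega_{k_0}-\omega_{k_0+1}$ and let $\mathcal G(z)\triangleq\frac1{2\pi}\log|\sin(z/2)|$ be the Green function of the cylinder.

\begin{lem}\label{lem front}
There exists $\Sigma\in\R$ with the following property. Suppose that at some time the interfaces of an admissible cap lie within a small distance $d$ of the parallels $\{\theta=\theta_k\}$. Then, during a time $d^{-1/6}$, they stay within $O(d^{1/3})$ of these parallels, and
\begin{equation}\label{front}
\partial_tz(a)=-J\int_0^{2\pi}\mathcal G\big(z(a)-z(b)\big)z'(b)\,db+\Sigma\Im z(a)+E\big(t,z(a)\big),
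\end{equation}
where $\|\nabla E(t,\cdot)\|_{C^{1/2}}\lesssim d^{1/6}$ on a horizontal strip containing the curve. The same holds for the Rankine vortex.
\end{lem}
\begin{proof}
Let $w\triangleq\zeta-\zeta_\star$. We start with the classical angular momentum argument. Since the areas agree, the conserved quantity $\int wx_3$ equals
$$-\sum_k(\omega_k-\omega_{k+1})\int_{U_k\triangle U_k^\star}|x_3-\cos\theta_k|.$$
All terms have the same sign. Each integral is $\gtrsim|U_k\triangle U_k^\star|^2$ and is initially $O(d^2)$. Hence $\|w\|_{L^1}\lesssim d$ at all times. The bound $\|u-u_\star\|_{L^\infty}\lesssim(\|w\|_{L^1}\|w\|_{L^\infty})^{1/2}$, see \cite[Lem.~2.3]{MR}, gives the confinement.

In the Mercator chart the velocity is $(\Omega(y),0)+\mathtt m^{-1}\nabla^\perp\mathcal G*(\mathtt mw)$, where $(\mathtt m\Omega)'=-\mathtt m\zeta_\star$. Near $y=0$ this gives $\Omega=\Omega(0)-\frac J2|y|+\Sigma y+\Omega_1$, with $\Omega_1\in C^{1,1}$ and $\Omega_1'(0)=0$. On a strip of width $O(d^{1/3})$ we have $\|\Omega_1'\|_{C^{1/2}}\lesssim d^{1/6}$.

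Put $w_0\triangleq J(\mathbf 1_{U_{k_0}}-\mathbf 1_{y>0})$. The field generated by $w-w_0$ is $O(d)$ in $C^2$ near $y=0$. The Laplacian of $\nabla^\perp\mathcal G*(\mathtt mw_0)-\mathtt m\nabla^\perp\mathcal G*w_0$ involves only $w_0$ and at most two derivatives of $\mathcal G*w_0$. By elliptic regularity this commutator is $O(\|w_0\|_{L^4})=O(d^{1/4})$ in $W^{2,4}_{\rm loc}\subset C^{1,1/2}_{\rm loc}$. Finally, by Green's formula, $\nabla^\perp\mathcal G*w_0-(\frac J2|y|,0)$ equals the integral term of \eqref{front} up to a constant.

In the plane, take $\mathtt m=e^{-2y}$ and use the conservation of $\int|\mathbf x|^2w$.
\end{proof}

By \eqref{sym} we normalize $J=2$. From now on $\nu>0$ is a small parameter, and we consider solutions of \eqref{front} with
\begin{equation}\label{standing}
\|\nabla E(t,\cdot)\|_{C^{1/2}}\leqslant\nu^6.
\end{equation}

\subsection{Velocity estimates scale by scale}
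A sequence of \textit{marks} $(a_j)_{j\geqslant0}$ satisfies $\frac72\leqslant a_0\leqslant\frac92$ and $\frac13\leqslant a_{j+1}/a_j\leqslant\frac23$. We take $a_j=4\cdot2^{-j}$, except just after a change of parametrization. The \textit{zones} are $A_j\triangleq\{a_{j+1}\leqslant|a|\leqslant a_j\}$. Note that a zone has a component on each side of $0$. For a $2\pi$-periodic function $f$, set
$$|f|_j\triangleq a_j^{1/2}[f]_{C^{1/2}(A_j)},\qquad\|f\|_{j,p}\triangleq\sup_{i\geqslant0}2^{-p|i-j|/100}\Big(\sup_{A_i}|f|+|f|_i\Big),\qquad\|f\|_j\triangleq\|f\|_{j,1}.$$
Let $H$ be the Hilbert transform, with $He^{\ii a}=-\ii e^{\ii a}$, and put $H_jf\triangleq Hf-Hf(a_j)$. Then $H_j^2=-1$ on functions vanishing at $a_j$. Our unknowns are
$$z'=e^g,\qquad g=\rho+\ii\vartheta,\qquad g_j=\rho_j+\ii\vartheta_j\triangleq g(a_j),\qquad V_j=P_j+\ii Q_j\triangleq e^{g-g_j}-1.$$
In all that follows $1+V_j$ avoids $(-\infty,0]$ on $A_j$, and $g-g_j$ is its principal logarithm there. Denoting averages by $\langle\cdot\rangle$, we have
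\begin{equation}\label{chain}
g_0=-\log\big(1+\langle V_0\rangle_{[0,2\pi]}\big),\qquad g_{j+1}-g_j=\log\big(1+V_j(a_{j+1})\big).
\end{equation}

The curve is \textit{$M$-regular} if, for all $i,j$ and $a<b$,
$$|g|_j\leqslant M,\qquad|\rho_i-\rho_j|\leqslant M+\tfrac{|i-j|}{1000},\qquad\int_a^b|z'|\leqslant M|z(b)-z(a)|.$$
A positive sequence $\beta$ is \textit{slow} if $\beta_i\leqslant2^{|i-j|/200}\beta_j$ for all $i,j$. If the curve is $M$-regular and $|g|_j\leqslant\beta_j$ with $\beta$ slow, then summing over the zones between $j$ and $i$ gives
\begin{equation}\label{gV}
\|g-g_j\|_j+\|V_j\|_j\lesssim_M\beta_j,\qquad\|g-g_j-V_j\|_{j,2}\lesssim_M\beta_j^2.
\end{equation}
The \textit{leading index} of $[a,b]$ is the smallest $l$ such that $[a,b]$ meets $A_l+2\pi\mathbb Z$. Modulo $2\pi$, a fixed proportion of $[a,b]$ lies in $A_l\cup A_{l+1}$, and the proportion in $A_{l+q}$ is $O((2/3)^q)$. Therefore
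\begin{equation}\label{chord}
\langle|f|\rangle_{[a,b]}\lesssim\|f\|_{l,10},\qquad z(b)-z(a)=z'(a_l)(b-a)\big(1+\langle V_l\rangle_{[a,b]}\big).
\end{equation}
In particular the curve is $2$-regular whenever $\sup_j\|V_j\|_j$ or $\sup_j|g|_j$ is small.

\begin{lem}\label{lem eq}
Let $z$ be an $M$-regular solution of \eqref{front}--\eqref{standing}. Then
\begin{equation}\label{PQ}
\partial_tP_j=(\Sigma+2\dot\vartheta_j)Q_j+\Re(\mathcal N_j+\mathcal E_j),\qquad\partial_tQ_j=-2\dot\rho_jQ_j+\Im(\mathcal N_j+\mathcal E_j),
\end{equation}
and the following bounds hold, with constants depending only on $M$.
\begin{enumerate}[label=(\roman*)]
\item $\|\mathcal E_j\|_j\lesssim\nu^6(\|Q_j\|_j+2^{-j/200})$ and $\|\mathcal N_j\|_j\lesssim\|Q_j\|_j$.
\item There is a real-bilinear map $\mathcal B_j$, independent of the curve, such that
$$\|\mathcal N_j+\ii H_jQ_j\|_{j,2}\lesssim\|V_j\|_j^2,\qquad\|\mathcal N_j+\ii H_jQ_j-\mathcal B_j(V_j,Q_j)\|_{j,3}\lesssim\|V_j\|_j^3.$$
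For $p,q\in\{1,2,3\}$ one has $\|H_jf\|_{j,p}\lesssim\|f\|_{j,p}$ and $\|\mathcal B_j(V,Q)\|_{j,p+q}\lesssim\|V\|_{j,p}\|Q\|_{j,q}$.
\item Let $\tilde a(a)$ be a circle diffeomorphism fixing $0$, with $|\log\tilde a'|_j\leqslant\beta_j$ for a small slow sequence $\beta$. Then the Hilbert transform $\tilde H$ in the variable $\tilde a$ satisfies $\|\tilde H_jf-H_jf\|_{j,2}\lesssim\beta_j\|f\|_j$.
\end{enumerate}
\end{lem}
\begin{proof}
\step{The equation} We differentiate \eqref{front} and expand the cotangent in partial fractions. By the Plemelj formula, ${\rm p.v.}\int_\R\frac{z'(b)\,db}{z(a)-z(b)}=0$. This identity and its conjugate give
$$\partial_tz'(a)=-\frac{\overline{z'(a)}}{2\pi}\,{\rm p.v.}\!\int_\R\frac{2\ii\,c\,Q(b)\,db}{\overline{z(a)}-\overline{z(b)}}+\Sigma\Im z'+E_zz'+E_{\bar z}\overline{z'},$$
where $c=z'(a_j)$ and $V=P+\ii Q$ stands for $V_j$. Here we wrote $z'=c(1+\overline V)+2\ii cQ$ in the integral. For a kernel $\mathsf k$, define
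$$T[\mathsf k]f(a)\triangleq\frac1\pi\,{\rm p.v.}\!\int_\R\Big(\frac{\mathsf k(a,b)}{a-b}-\frac{\mathsf k(a_j,b)}{a_j-b}\Big)f(b)\,db,$$
and put
$$Y(a,b)\triangleq\langle\overline V\rangle_{[a,b]},\qquad\mathcal N_j\triangleq-\ii(1+\overline V)\,T\big[\tfrac1{1+Y}\big]Q.$$
Then
$$c^{-1}\partial_tz'=(1+\overline V)c_1+(1+V)\big(c_2-\tfrac\ii2\Sigma\big)+\mathcal N_j+\mathcal E',$$
where $c_1$ does not depend on $a$, $c_2=E_z(z(a_j))=O(\nu^6)$, and $\mathcal E'=c^{-1}[\nabla E(z)-\nabla E(z(a_j))]z'$. At $a=a_j$ this reads $\dot g_j=c_1+c_2-\frac\ii2\Sigma$. Hence
$$\partial_tV=c^{-1}\partial_tz'-(1+V)\dot g_j=-2\ii Q\big(\dot g_j+\tfrac\ii2\Sigma-c_2\big)+\mathcal N_j+\mathcal E',$$
which is \eqref{PQ} with $\mathcal E_j=\mathcal E'+2\ii c_2Q$.

Say that $f$ has \textit{size} $(\alpha_i)$ if $\sup_{A_i}|f|+|f|_i\lesssim\alpha_i$. By $M$-regularity, $1+V$ has size $e^{\rho_i-\rho_j}$, and $|z(a)-z(0)|\lesssim0.7^i$ on $A_i$. So $\mathcal E'$ has size $\nu^6e^{\rho_i-\rho_j}0.7^{\min(i,j)/2}$, and the bound on $\mathcal E_j$ follows.

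\step{A kernel estimate} Let $f$ and $V$ have sizes $(\alpha_i)$ and $(v_i)$, two sequences that vary by a factor $O(2^{|i-l|/25})$ between any indices $i$ and $l$. Let $\mathsf k=Y^p(1+Y)^{-q}$ with $p\in\{0,1,2\}$ and $q\in\{0,1\}$. We claim that
\begin{equation}\label{kernel}
|T[\mathsf k]f|_i\lesssim\alpha_i\alpha_i',\qquad\alpha_i'\triangleq v_i^pe^{q(\rho_j-\rho_i)}.
\end{equation}
If $[a,b]$ has leading index $l$, the chord-arc condition gives $|1+Y|\geqslant M^{-1}\langle|1+V|\rangle_{[a,b]}\gtrsim e^{\rho_l-\rho_j}$. With \eqref{chord}, we get $|\mathsf k|\lesssim\alpha_l'$. Rescale so that $a_i=1$, take $a,a'\in A_i$, and split $f$ by smooth cutoffs into three parts.

For $b$ close to the component of $A_i$ containing $a$, we have $|\mathsf k(a,b)-\mathsf k(b,b)|\lesssim\alpha_i'|a-b|^{1/2}$ and $|\partial_a\mathsf k|\lesssim\alpha_i'|a-b|^{-1/2}$. The term $\mathsf k(b,b)f(b)$ is handled by the boundedness of $H$ on $C^{1/2}$. The remaining kernel is $O(\alpha_i'|a-b|^{-1/2})$, with $a$-derivative $O(\alpha_i'|a-b|^{-3/2})$. It therefore maps $L^\infty$ into $C^{1/2}$.

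For the other $b$ with $|b|\leqslant1.2$, the kernel $\mathsf k/(a-b)$ and its $a$-derivative are $O(\alpha_i')$, and $\int_{|b|\leqslant1.2}|f|\lesssim\alpha_i$.

For $|b|\geqslant1.1$, the identity $Y(a,b)-Y(a',b)=\frac{a'-a}{b-a}\big(Y(a,a')-Y(a',b)\big)$ gives
$$\Big|\frac{\mathsf k(a,b)}{a-b}-\frac{\mathsf k(a',b)}{a'-b}\Big|\lesssim\alpha_i'|a-a'|\,|b|^{-7/4}.$$
The mean of $|f|$ on $[-r,r]$ is $O(\alpha_ir^{1/4})$ for $r\geqslant1$, so this part converges. This proves \eqref{kernel}.

\step{Conclusion} In each application $\alpha_i\alpha_i'$ increases geometrically with $|i-j|$. Since $T[\mathsf k]f(a_j)=0$, summing \eqref{kernel} shows that $T[\mathsf k]f$ has size $\alpha_i\alpha_i'$. When $q=1$, the prefactor $1+\overline V$ cancels $e^{\rho_j-\rho_i}$. This proves (i). For (ii), use $\frac1{1+Y}=1-\frac Y{1+Y}=1-Y+\frac{Y^2}{1+Y}$ and set $\mathcal B_j(V,Q)\triangleq\ii T[Y]Q-\ii\overline VH_jQ$. For (iii), apply \eqref{kernel} to the flat curve $z=\tilde a(a)$, for which $\tilde H_jf-H_jf=H_j(Vf)-T[\frac Y{1+Y}]((1+V)f)$.
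\end{proof}

\subsection{Evolution over one period}
To a parametrized curve we attach the complex increments of its slope,
$$W_j\triangleq(\vartheta+\ii H\vartheta)(a_{j+1})-(\vartheta+\ii H\vartheta)(a_j),\qquad S_j\triangleq\sum_{i<j}W_i.$$
From here on, $\Delta$ denotes the increment over a time $2\pi$.

\begin{prop}\label{prop period}
There exists $\eta_0\in(0,10^{-4})$ such that the following holds for $\nu\leqslant\eta\leqslant\eta_0$. Let $\beta$ be slow, with $\nu^5\leqslant\beta_0\leqslant\nu$ and $\epsilon_j\triangleq\sum_{i\leqslant j}\beta_i\leqslant\eta$ for all $j$. Assume that $|\vartheta|_j\leqslant\beta_j$ and $|\rho|_j\leqslant\eta$ at time $0$, and compute $W_j$, $S_j$ at that time. Then, for $0\leqslant t\leqslant2\pi$,
\begin{equation}\label{during}
|g(t)-g(0)|_j\lesssim\beta_j,\qquad|\dot g_j|\lesssim\epsilon_j,\qquad\vartheta_j(t)=\Re(e^{\ii t}S_j)+O(\eta\epsilon_j+\nu).
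\end{equation}
Moreover,
\begin{gather}
\big|e^{2\Delta\rho_j}\vartheta(2\pi)-\vartheta(0)\big|_j\lesssim\beta_j(\beta_j\epsilon_j+\nu),\qquad|\Delta\rho|_j\lesssim\beta_j\epsilon_j+\nu,\label{return}\\
\Delta\rho_j=2\pi(1+\Sigma^2)\sum_{i<j}\Im(\overline{S_i}W_i)+O\Big(\eta\epsilon_j^2+\sum_{i\leqslant j}\beta_i^2+\nu\Big).\label{area}
\end{gather}
\end{prop}
\begin{proof}
\step{Choice of labels} The functions $\vartheta$ and $\rho(t)-\rho(0)$ are attached to the particles. A relabeling that fixes $0$ and has $|\log\tilde a'|_j\lesssim\eta$ sends the marks to marks. It changes the norms $\|\cdot\|_{j,p}$ by bounded factors and, by Lemma \ref{lem eq}-(iii), it changes $W_j$ by $O(\eta\beta_j)$. We may therefore relabel.

First pass to constant speed, and let $H^0$ be the Hilbert transform in that variable. Then choose labels in which $\rho(0)=\Sigma H^0\vartheta(0)+{\rm const}$. Now $|g(0)|_j\lesssim\beta_j$. By Lemma \ref{lem eq}-(iii) and \eqref{gV},
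\begin{equation}\label{gauge}
\|P_j(0)-\Sigma H_jQ_j(0)\|_{j,2}\lesssim\beta_j^2.
\end{equation}

\step{A priori bounds} As long as $\|V_j\|_j\leqslant\eta^{-1/2}\beta_j$ for all $j$, the curve is $2$-regular, and \eqref{PQ} gives $\|\partial_tV_j\|_j\lesssim(1+|\dot g_j|)\|V_j\|_j+\nu\beta_j$. By \eqref{chain} and induction on $j$, we get $|\dot g_j|\leqslant1$. Gr\"onwall's lemma then yields $\|V_j\|_j+\|\partial_tV_j\|_j\lesssim\beta_j$, so this bound holds on all of $[0,2\pi]$. By \eqref{chain} again, $|g_j|+|\dot g_j|\lesssim\epsilon_j$.

\step{Proof of \eqref{return}} Let $e^{-tH_j}=\cos t-H_j\sin t$, and put $Q^0(t)\triangleq e^{-tH_j}Q_j(0)$ and $V^0\triangleq(\Sigma H_j+\ii)Q^0$. Note that $\partial_t(\Sigma H_jQ^0)=\Sigma Q^0$. From \eqref{PQ} and \eqref{gauge},
\begin{equation}\label{first}
\|V_j-V^0\|_{j,2}\lesssim\beta_j(\epsilon_j+\nu).
\end{equation}
Consequently $\tilde Q\triangleq e^{2(\rho_j(t)-\rho_j(0))}Q_j$ satisfies, in the norm $\|\cdot\|_{j,3}$,
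$$\partial_t\big(e^{tH_j}\tilde Q\big)=e^{tH_j}\Im\mathcal B_j(V^0,Q^0)+O(\beta_j^2\epsilon_j+\nu\beta_j).$$
The main term is a homogeneous cubic polynomial in $(\cos t,\sin t)$, so its integral over a period vanishes. Hence $\tilde Q(2\pi)=Q_j(0)+O(\beta_j^2\epsilon_j+\nu\beta_j)$. On $A_j$ and the adjacent zones, $\vartheta-\vartheta_j=Q_j-P_jQ_j+O(\beta_j^3)$ and $\rho-\rho_j=\log|1+V_j|$. Since $V^0$ is $2\pi$-periodic in time, \eqref{first} now gives \eqref{return}.

\step{Proof of \eqref{area}} Let $w_j(t)\triangleq(Q_j+\ii H_jQ_j)(a_{j+1})$. By \eqref{PQ} and \eqref{chain}, with errors $O(\beta_j^2+\nu\beta_j)$,
\begin{equation}\label{odes}
\dot w_j\approx(\ii-2\dot\rho_j)w_j,\qquad\dot\rho_{j+1}-\dot\rho_j\approx(\Sigma+2\dot\vartheta_j)\Re w_j,\qquad\dot\vartheta_{j+1}-\dot\vartheta_j\approx\Re\dot w_j.
\end{equation}
Thus $w_j=e^{\ii t}W_j+O(\eta\beta_j)$. Summing in $j$, we obtain the last estimate of \eqref{during}, together with
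$$\dot\rho_j=\Sigma\Re(e^{\ii t}S_j)+O(\eta\epsilon_j+\nu),\qquad\dot\vartheta_j=-\Im(e^{\ii t}S_j)+O(\eta\epsilon_j+\nu).$$
In particular $\Delta\rho_j=O(\eta\epsilon_j+\nu)$. We now allow errors $O(\beta_j(\eta\epsilon_j+\beta_j+\nu))$. The first equation of \eqref{odes} gives $\Delta w_j\approx0$. Integrating its imaginary part, we find
$$\int_0^{2\pi}\Re w_j\approx2\int_0^{2\pi}\dot\rho_j\Im w_j\approx2\pi\Sigma\Im(\overline{S_j}W_j).$$
Similarly $2\int_0^{2\pi}\dot\vartheta_j\Re w_j\approx2\pi\Im(\overline{S_j}W_j)$. We integrate the second equation of \eqref{odes} and sum in $j$, using $\Delta\rho_0=O(\nu)$. This gives \eqref{area}.
\end{proof}

\section{Proof of the filamentation}\label{sec proof}
Until the last step of this section, time runs in the direction in which the interface relaxes. We first treat the long weakly nonlinear stage. We then describe the motion on bounded time intervals, and finally produce the burst of strain.

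\subsection{The weakly nonlinear stage}
\subsubsection{A self-similar spiral}
\begin{lem}\label{lem spiral}
There exist $K\geqslant10$ and smooth functions $R:\R\to\R$ and $\mathcal S:\R\to\mathbb C$, vanishing at $-\infty$, such that
$$\mathcal S'=K^{-1/2}(1+\ii K)e^{(1+\ii K)s-2R},\qquad R''=2\Im(\overline{\mathcal S}\mathcal S'),$$
with $|R'|+|R''|\lesssim\min(e^{2s},1)$ on $\R$ and $R'\geqslant0.9$ on $[3,\infty)$.
\end{lem}
\begin{proof}
A contraction argument gives a solution near $-\infty$ with $R,R'=O(e^{2s})$. Set $A\triangleq e^{s-2R}$, $I\triangleq\int_{-\infty}^sA$ and $D\triangleq K^{1/2}\mathcal S-e^{\ii Ks}A$. Then
$$A'=(1-2R')A,\qquad D'=2R'Ae^{\ii Ks},\qquad R''=2A^2+2A\Im\big((K^{-1}+\ii)e^{\ii Ks}\overline D\big).$$
Consider the maximal interval on which $|R'|<2$ and $|D|<I<10$. There, with constants independent of $K$, we have $A\leqslant5I$, $|R''|\lesssim AI$ and $|(R'A)'|\lesssim A$. An integration by parts gives $|D|\lesssim I/K$, so that
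$$R''=2e^{2s-4R}+O(AI/K).$$
Without the error term, the solution is $R_\infty=\frac12\log(1+e^{2s})$. By Gr\"onwall's lemma, $R-R_\infty$ and its derivative are $O(e^{2s}/K)$ for $s\leqslant3$. For large $K$ it follows that $|R'(3)-1|<0.01$, $A(3)<0.06$ and $I(3)<2$. Beyond $s=3$, and as long as $R'\geqslant0.9$, we have $A\leqslant0.06\,e^{-0.8(s-3)}$. Hence $\int_3^s|R''|\leqslant0.01+O(1/K)$. For large $K$, all the assumed inequalities therefore persist on $\R$.
\end{proof}

We fix this $K$ and introduce
$$s(x,t)\triangleq x+\tfrac12\log t,\qquad m(x,t)\triangleq\min(e^x,t^{-1/2}),\qquad Z_\star(x,t)\triangleq\frac{1+\ii K}{\sqrt{(1+\Sigma^2)K}}\,e^{(1+\ii K)x-2R(s)}.$$
Then $S_\star\triangleq\int_{-\infty}^xZ_\star=(1+\Sigma^2)^{-1/2}t^{-(1+\ii K)/2}\mathcal S(s)$, and Lemma \ref{lem spiral} gives
\begin{equation}\label{selfsim}
\partial_t[R(s)]=(1+\Sigma^2)\int_{-\infty}^x\Im(\overline{S_\star}Z_\star),\qquad|Z_\star|+|\partial_xZ_\star|\lesssim t^{-1/2}\min(e^s,e^{-3s/4}).
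\end{equation}

\subsubsection{Confinement near the spiral}
We link $x$ to the zones through a grid. Given $0<\kappa\leqslant\kappa_0\leqslant10^{-4}$ and a large even integer $n$, let $j\mapsto x_j$ solve
$$\frac{dx_j}{dj}=\min\big(\kappa_0,\kappa e^{|x_j|/2}\big),\qquad x_n=0.$$
For integers $j$, set
$$\kappa_j\triangleq x_{j+1}-x_j,\qquad B_j\triangleq\kappa_je^{-|x_j|},\qquad m_j(t)\triangleq m(x_j,t),\qquad s_j(t)\triangleq s(x_j,t),\qquad\nu\triangleq e^{-\kappa_0n/3}.$$
We have $B_j\lesssim\kappa$, $\sum_jB_j\lesssim1$ and $x_j=\kappa_0(j-n)+O_\kappa(1)$. In particular $e^{x_0}\asymp_\kappa\nu^3$. The step $\kappa_0$ will determine $\alpha$, whereas $\kappa$ will depend on $h$ and $\mu$.

\begin{defin}
A curve is $\eta$-close at time $t$ if, for all $j$,
\begin{equation}\label{close}
|\rho|_j\leqslant\eta,\qquad|\vartheta|_j\leqslant\eta\,m_j(t),\qquad\sum_{i\leqslant j}|\vartheta|_i\leqslant C_0m_j(t),\qquad\sum_{i<j}|W_i-\kappa_iZ_\star(x_i,t)|\leqslant\eta\,m_j(t)+\nu.
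\end{equation}
The constant $C_0$ depends only on $\zeta_\star$ and is fixed in the proof of Lemma \ref{lem scheme}.
\end{defin}

\begin{prop}\label{prop cascade}
Let $\eta$ be small enough, $\kappa_0\leqslant\eta$, and $t_0\in2\pi\mathbb N$ with $t_0\geqslant\eta^{-2}$. Let $n$ be large, and suppose that the curve is $\eta$-close at time $t_0$. Set
$$\beta_j\triangleq\nu^42^{-j/400}+\sum_i2^{-|i-j|/400}|\vartheta(t_0)|_i,\qquad L_j(t)\triangleq\rho_j(t)-\rho_j(t_0).$$
Then, for $t_0\leqslant t\leqslant\nu^{-1/2}$,
\begin{equation}\label{casc1}
|\rho|_j\lesssim\eta,\qquad|\vartheta|_j\lesssim\beta_j,\qquad|\dot g_j|+\sum_i|\vartheta|_i\lesssim t^{-1/2},\qquad\|\vartheta\|_{L^\infty}\asymp t^{-1/2}.
\end{equation}
If in addition $t\in2\pi\mathbb N$, then
\begin{equation}\label{casc2}
e^{-2L_j(t)}\lesssim\Big(\frac{m_j(t)}{m_j(t_0)}\Big)^{7/4},\qquad\sum_{i<j}\big|e^{-2L_i(t)}W_i(t_0)-\kappa_iZ_\star(x_i,t)\big|\lesssim\eta\,m_j(t)+\nu.
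\end{equation}
\end{prop}
\begin{proof}
Since $m_i\leqslant e^{\kappa_0|i-j|}m_j$, we have $\beta_j\lesssim\eta m_j(t_0)$ and $\sum_{i\leqslant j}\beta_i\lesssim m_j(t_0)$. Let $L_j^\star(t)\triangleq R(s_j(t))-R(s_j(t_0))$. We argue by induction on $t\in2\pi\mathbb N$, and all sums over time run over $2\pi\mathbb N$. Assume that
\begin{equation}\label{boot}
|\rho|_j\leqslant\eta_0,\qquad\big|e^{2L_j}\vartheta-\vartheta(t_0)\big|_j\leqslant\beta_j,\qquad|\Delta L_j-\Delta L_j^\star|\leqslant\tfrac1{100}m_j^2+\nu^{3/4}.
\end{equation}
The first two bounds are assumed at the times $\leqslant t$, and the third on the periods that end by time $t$.

\step{Decay} The periods with $s_j\leqslant3$ contribute $O(1)$ to $L_j$. On the others, $\Delta L_j\geqslant0.44\,\Delta\log t-\nu^{3/4}$. This proves the first bound of \eqref{casc2}, and the same bound holds for $L_j^\star$.

The sequence $\beta_j(t)\triangleq2\beta_je^{-2L_j(t)}$ dominates $|\vartheta(t)|_j$. It is slow because $|L_{j+1}-L_j|\leqslant2\eta_0$, and it satisfies $\nu^5\leqslant\beta_0(t)\leqslant\nu$. Grouping the indices according to the dyadic value of $m_i(t_0)/m_i(t)$, we obtain
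$$\beta_j(t)\lesssim\eta\,m_j(t),\qquad\epsilon_j(t)\triangleq\sum_{i\leqslant j}\beta_i(t)\lesssim m_j(t)\leqslant\eta.$$
Furthermore,
$$\sum_{t'\leqslant t}\beta_j(t')\epsilon_j(t')\lesssim\eta\,m_j(t_0)^{-3/4}\int_{t_0}^\infty m_j(t')^{11/4}dt'\lesssim\eta.$$
So Proposition \ref{prop period} applies on every period up to $t+2\pi$. Summing \eqref{return} gives, up to that time,
\begin{equation}\label{improved}
|\rho|_j\lesssim\eta,\qquad\big|e^{2L_j}\vartheta-\vartheta(t_0)\big|_j\lesssim\eta\beta_j.
\end{equation}
This improves the first two bounds of \eqref{boot}. It also allows us to use Proposition \ref{prop period} with a parameter $O(\eta)$. Since $|L_i-L_j|\lesssim\eta|i-j|$, the function $\vartheta(t)-e^{-2L_j}\vartheta(t_0)$ is $O(\eta\beta_j(t))$ in $\|\cdot\|_j$ modulo constants. Therefore
$$W_j(t)=e^{-2L_j}W_j(t_0)+O(\eta\beta_j(t)).$$

\step{Comparison with the spiral} Let $e_j(t)\triangleq\sum_{i<j}|W_i(t)-\kappa_iZ_\star(x_i,t)|$. We compare \eqref{area} with \eqref{selfsim}. Replacing the integrals in $x$ and $t$ by sums costs $O((\kappa_0+t^{-1})m_j^2+\nu)$, so
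\begin{equation}\label{cmp1}
|\Delta L_j-\Delta L_j^\star|\lesssim m_je_j+\eta m_j^2+\nu.
\end{equation}
Next, $Z_\star(x_i,t)=e^{-2L_i^\star}Z_\star(x_i,t_0)$. By \eqref{selfsim},
$$|Z_\star(x_i,t_0)|\Big(\frac{m_i(t)}{m_i(t_0)}\Big)^{7/4}\lesssim t^{-1/2}\min\big(e^{s_i(t)},e^{-3s_i(t)/4}\big).$$
Together with \eqref{close} and the previous step, this yields
\begin{equation}\label{cmp2}
e_j\lesssim\eta m_j+\nu+t^{-1/2}\sum_{i<j}\kappa_i\min(e^{s_i},e^{-3s_i/4})\,|L_i-L_i^\star|.
\end{equation}
Let $F(s)$ be the supremum of $|L_j-L_j^\star|(t')/(1+s_j(t')_+)$ over the pairs $(j,t')$ with $t'\leqslant t$ and $s_j(t')\leqslant s$, with $F(s)=0$ if there is no such pair. This function is bounded and nondecreasing. The last sum in \eqref{cmp2} is thus $\lesssim\int_{-\infty}^{s_j}e^{-|s|/2}F(s)\,ds$. We insert \eqref{cmp2} into \eqref{cmp1} and sum over time, using $\sum_{t''\leqslant t'}m_j(t'')(t'')^{-1/2}\lesssim1+s_j(t')_+$. We get
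$$F(s)\lesssim\eta+\int_{-\infty}^se^{-|s'|/2}F(s')\,ds'.$$
The kernel is integrable, so $F\lesssim\eta$ by Gr\"onwall's lemma. Now \eqref{cmp2} gives $e_j\lesssim\eta m_j+\nu$, and hence the second bound of \eqref{casc2}. Then \eqref{cmp1} gives the third bound of \eqref{boot} on the next period. This closes the induction.

\step{Proof of \eqref{casc1}} The upper bounds follow from the above and \eqref{during}. For $t\leqslant t'\leqslant t+2\pi$ we also have $\vartheta_j(t')=\Re(e^{\ii t'}S_\star(x_j,t))+O(\eta t^{-1/2})$. Since $\mathcal S\sim K^{-1/2}e^{(1+\ii K)s}$ at $-\infty$, the function $\mathcal S$ takes two values that are linearly independent over $\R$. This gives the lower bound.
\end{proof}

\subsection{Evolution on bounded time intervals}
A \textit{profile} is a smooth function $Z:\R\to\mathbb C$ that vanishes for large $x$ and satisfies $\limsup_{x\to-\infty}e^{-x}(|Z|+|Z'|)\leqslant K^2$. Given a starting time $t_1$, the \textit{profile system} for $G(x,t)=\rho+\ii\vartheta$ is
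\begin{equation}\label{system}
\partial_x\vartheta=\Re Z(x,t),\qquad\partial_x\partial_t\rho=(\Sigma+2\partial_t\vartheta)\,\partial_x\vartheta,\qquad Z(x,t)\triangleq Z(x)e^{\ii(t-t_1)-2\rho(x,t)},
\end{equation}
with $\rho(\cdot,t_1)=0$ and $G(-\infty,\cdot)=0$.

Integrate the second equation in time. Then \eqref{system} is an ordinary differential equation in $x$ with values in $W^{1,1}(t_1,t_2)$, which we equip with the norm $\|G\|_{L^\infty}+\|\dot G\|_{L^1}$. On bounded sets, its vector field and its Lipschitz constant are $O(e^x)$. So it has a unique solution near $x=-\infty$, which extends in $x$ as long as it stays bounded. The solution is $C^1$ in time, because $\partial_tG$ solves a linear equation in $x$ with continuous coefficients.

If $G$ exists for all $x$, then each $Z(\cdot,t)$ is a profile from which the system can be restarted, and we write $G^\infty\triangleq G(+\infty,\cdot)$. A profile is \textit{$\eta$-close at time $t$} if $\int_{-\infty}^x|Z-Z_\star(\cdot,t)|\leqslant\eta\,m(x,t)$ for all $x$.

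\subsubsection{From profiles to interfaces}
Let $Z$ be a profile, $h\in C_c^\infty((0,1))$ and $\chi\in\{\ii\pm\frac\pi2\}$. Let $\mathfrak h$ be the $2\pi$-periodic extension of $h'(a/a_{2n+1}-1)$. Modulo $2\pi$ it is supported in $A_{2n}$, and it vanishes at every mark. We prescribe $\Gamma_{k_0}$ at time $t_1$ by
\begin{equation}\label{datum}
z'=e^{c+\ii\Re\Theta}(1+\chi\mathfrak h),\qquad\Theta(a)\triangleq\sum_{i\geqslant n/2}\kappa_iZ(x_i)\,\mathsf e_i(a),\qquad\mathsf e_i(a)\triangleq\frac{a_i}{a_i+1-e^{\ii a}}\cdot
\end{equation}
The sum is finite. The constant $c=O(n2^{-n/2})$ is chosen so that $z'$ has mean one, and a vertical translation restores the area. The other interfaces are taken to be exact parallels. For large $n$, Lemma \ref{lem front} applies with $d=2^{-n/3}$, so \eqref{standing} holds during a time $\nu^{-1}$.

From now on, $o(1)$ denotes a quantity that tends to $0$, uniformly in $j$ and $t$, as $n\to\infty$ and then $\kappa\to0$, all other parameters being fixed.

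The function $\Theta$ is holomorphic in $e^{\ii a}$, so $H\Re\Theta=\Im\Theta+{\rm const}$. We have
$$|\mathsf e_i|_j\lesssim2^{-|i-j|},\qquad\mathsf e_i(a_j)=(1-\ii2^{i-j})^{-1}+O(\min(a_i,a_j)).$$
The differences $(1-\ii2^{i-j-1})^{-1}-(1-\ii2^{i-j})^{-1}$ sum to $1$ over $i\in\mathbb Z$. Fix any $X>0$. Since $\kappa_j=o(1)$ when $x_j$ stays bounded, the increments of $j\mapsto\kappa_jZ(x_j)$ are $O(r_j)$, where $r_j\triangleq(\kappa_0\mathbf 1_{x_j\leqslant-X}+o(1))B_j$. Therefore
\begin{equation}\label{Theta}
|\Theta|_j\lesssim\kappa_j|Z(x_j)|+r_j,\qquad|\Theta(a_{j+1})-\Theta(a_j)-\kappa_jZ(x_j)|\lesssim r_j+r_j',\qquad\sum_jr_j'=o(1)\,\nu.
\end{equation}
The terms $r_j'$ account for the omitted indices $i<n/2$ and for the errors $O(\min(a_i,a_j))$. Finally, set $\Lambda_j\triangleq2^{-|j-2n|/400}$. Then $\|\mathfrak h\|_j\lesssim_h\Lambda_j$, and
\begin{equation}\label{separation}
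\Lambda_j=o(1)B_j\quad\textnormal{for }j\leqslant\tfrac{3n}2,\qquad\sum_{j\geqslant3n/2}B_j=o(1).
\end{equation}

\begin{lem}\label{lem scheme}
Suppose that the solution issued from \eqref{datum} is $M$-regular on $[t_1,t_2]$ and that $\sup_j\|g_j\|_{W^{1,1}}\leqslant M$, where $M$ and $t_2$ are bounded independently of $\kappa$ and $n$. Then the following holds for $j\leqslant3n/2$, and for all $j$ if $h=0$.
\begin{enumerate}[label=(\roman*)]
\item $\|V_j\|_j\leqslant C_1B_j$, with $C_1$ independent of $\kappa$ and $n$.
\item If the solution of \eqref{system} exists on $[-\infty,\bar x]$, with $\bar x\leqslant\infty$, then $\|g_j-G(x_j,\cdot)\|_{W^{1,1}}=o(1)$ for $x_j\leqslant\bar x$.
\item If $\bar x=\infty$ and $Z(\cdot,t_2)$ is $\eta$-close at time $t_2$, with $\kappa_0\leqslant\eta\leqslant1$, then \eqref{close} holds at time $t_2$ with $O(\eta)$ and $C_0/2$ in place of $\eta$ and $C_0$, for $\kappa$ small and $n$ large.
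\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ By \eqref{PQ}, Lemma \ref{lem eq}-(i) and Gr\"onwall's lemma, $\|V_j\|_j$ and $|g|_j$ are bounded by a constant times $B_j+\Lambda_j$ for all $j$. The term $\Lambda_j$ is absent if $h=0$. We conclude by \eqref{separation}.

$(ii)$ Since $B_j\lesssim\kappa$, Lemma \ref{lem eq}-(ii) gives $(\partial_t+H_j)(e^{2\rho_j}Q_j)=o(1)B_j$ in $\|\cdot\|_{j,2}$. Hence
\begin{equation}\label{linear}
e^{2\rho_j}Q_j=\Re\big(e^{\ii(t-t_1)}(\Theta-\Theta(a_j))\big)+o(1)B_j
\end{equation}
in that norm, and the same holds after one time derivative. We evaluate \eqref{linear} at $a_{j+1}$, and use \eqref{Theta}, the equation for $P_j$ and \eqref{chain}. This gives
$$\vartheta_{j+1}-\vartheta_j\approx\kappa_je^{-2\rho_j}\Re\big(e^{\ii(t-t_1)}Z(x_j)\big),\qquad\rho_{j+1}-\rho_j\approx\int_{t_1}^t(\Sigma+2\dot\vartheta_j)(\vartheta_{j+1}-\vartheta_j),\qquad g_0\approx0.$$
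Since $X$ is arbitrary in \eqref{Theta}, the $W^{1,1}$ norms of the errors sum to $o(1)$. This is the explicit Euler scheme for \eqref{system}. Its total truncation error is at most a constant times $\sum_j\kappa_jB_j\lesssim\kappa$. The discrete Gr\"onwall lemma gives (ii).

$(iii)$ Choose $X\geqslant\log t_2$ so large that $|\rho(x,t_2)|\leqslant1$ and $|Z(x)|\leqslant2K^2e^x$ for $x\leqslant-X$. By \eqref{gV}, \eqref{Theta}, \eqref{linear} and (ii), at time $t_2$,
$$|\rho|_j=o(1),\qquad|\vartheta|_j\lesssim\kappa_j|Z(x_j,t_2)|+r_j,\qquad\sum_{i<j}|W_i-\kappa_iZ(x_i,t_2)|\lesssim\sum_{i<j}r_i+o(1)\nu.$$
Both $\kappa_j|Z(x_j,t_2)|$ and $\sum_{i\leqslant j}r_i$ are $\lesssim(\kappa_0+o(1))m_j(t_2)$. So are the errors made in replacing the integrals of $|Z(\cdot,t_2)|$ and $|(Z-Z_\star)(\cdot,t_2)|$ by Riemann sums. Finally, $\int_{-\infty}^x|Z(\cdot,t_2)|\lesssim m(x,t_2)$ by \eqref{selfsim}. Thus $\sum_{i\leqslant j}|\vartheta|_i\leqslant\frac12C_0m_j(t_2)$ for some $C_0$ depending only on $\zeta_\star$, which we now fix. The other bounds in \eqref{close} follow.
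\end{proof}

\subsubsection{Global solutions of the profile system}
\begin{lem}\label{lem global}
Let $\eta$ be small enough and $t_0\in2\pi\mathbb N$ with $t_0\geqslant\eta^{-2}$. If the profile $Z$ is $\eta$-close at time $t_0$, then the solution of \eqref{system} started at $t_0$ exists on $\R\times[t_0,\infty)$. The profile $Z(\cdot,t)$ is $O(\eta)$-close at every later time $t\in2\pi\mathbb N$, and
\begin{equation}\label{decay}
|\vartheta^\infty(t)|+|\dot G^\infty(t)|\lesssim t^{-1/2},\qquad e^{-2\rho^\infty(t)}\lesssim(t_0/t)^{7/8}.
\end{equation}
\end{lem}
\begin{proof}
Take $\kappa_0\leqslant\eta$ and the datum \eqref{datum} with $h=0$ and $t_1=t_0$. It is $O(\eta)$-close, by Lemma \ref{lem scheme} with $t_2=t_1$. By Proposition \ref{prop cascade}, the hypotheses of Lemma \ref{lem scheme} hold on every fixed interval $[t_0,t_2]$. By point (ii) of that lemma, $\|G(x,\cdot)\|_{W^{1,1}}\leqslant M$ wherever $G$ exists. So $G$ exists for all $x$. It remains to let $n\to\infty$ and then $\kappa\to0$ in \eqref{casc1} and \eqref{casc2}.
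\end{proof}

\subsection{Stretching argument}
We now fix $\eta$, depending only on $\zeta_\star$, so small that Proposition \ref{prop cascade} applies with each of the finitely many multiples $O(\eta)$ met below. We also fix $\kappa_0\triangleq\min(\eta,10^{-4})$.

\begin{lem}\label{lem burst}
Let $\mu'>0$. There exist times $t_*\geqslant\eta^{-2}$ and $T_1\in2\pi\mathbb N$ with $T_1\geqslant2t_*$, a real number $v\neq0$, and functions $G^0=\rho^0+\ii\vartheta^0$ and $D$ in $C^1([t_*,T_1])$, such that
$$|\vartheta^0(t_*)|\leqslant\mu',\qquad D(t_*)=0,\qquad\dot D(t_*)=\ii v,\qquad D\neq0\textnormal{ on }(t_*,T_1],$$
and such that the following holds. For every $\delta\in(0,\frac12)$ there is a profile whose solution, started at $t_*$, exists on $\R\times[t_*,T_1]$, is $O(\eta)$-close at time $T_1$, and satisfies
\begin{equation}\label{burst}
e^{G^\infty(t)}=e^{G^0(t)-\rho^0(t_*)}\Big(1+\frac{1-\delta}\delta D(t)\Big).
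\end{equation}
\end{lem}
\begin{proof}
\step{An explicit solution} Take $t_0\in2\pi\mathbb N$ large. Cut off $Z_\star(\cdot,t_0)$ to obtain a profile that is $\frac\eta2$-close and vanishes for $x\geqslant X$. Let $G^0$ be the function $G^\infty$ given by Lemma \ref{lem global}. For $t_0$ large, $|\vartheta^0|\leqslant\mu'$. Given $\tau\geqslant t_0$, let $U=U_1+\ii U_2$ satisfy
$$U_2(t)=e^{-2\rho^0(t)}\sin(t-\tau),\qquad\dot U_1=(\Sigma+2\dot\vartheta^0)U_2.$$
Let $\lambda(x)$ be smooth, real and monotone, equal to $0$ for $x\leqslant X$ and constant for $x\geqslant X+1$. We claim that, as long as $\Pi\triangleq1+\lambda(x)U(t)$ does not vanish,
\begin{equation}\label{explicit}
G(x,t)=G^0(t)+\log\Pi,\qquad Z(x,t)=-\ii\lambda'(x)e^{\ii(t-\tau)-2\rho(x,t)}
\end{equation}
extends the solution of \eqref{system} to $x\geqslant X$. The normalization of $\rho$ is restored by subtracting its value at the starting time.

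Indeed, $\partial_x\vartheta=\lambda'U_2/|\Pi|^2=\Re Z$. Moreover, since $\overline\Pi=\Pi-2\ii\lambda U_2$,
$$\partial_x\partial_t\rho=\lambda'\Re\frac{\dot U}{\Pi^2}=\frac{\lambda'}{|\Pi|^2}\Big(\dot U_1+2\lambda U_2\Im\frac{\dot U}\Pi\Big)=(\Sigma+2\partial_t\vartheta)\,\partial_x\vartheta.$$

We may assume that $\Sigma+2\dot\vartheta^0\not\equiv0$. Otherwise, we apply \eqref{explicit} once with $U_1=0$ and a small $\lambda$. The profile remains $\eta$-close at time $t_0$, and $\vartheta^0$ changes by the nonconstant function $\arctan(\lambda U_2)$.

\step{Choice of the parameters} Let $F\triangleq(\Sigma+2\dot\vartheta^0)e^{-2\rho^0}$ and take
$$U_1(t)\triangleq-\int_t^\infty F(t')\sin(t'-\tau)\,dt'.$$
By \eqref{decay}, both $\dot\vartheta^0e^{-2\rho^0}$ and $\partial_te^{-2\rho^0}$ are integrable. So the integral converges, after an integration by parts in the term with $\Sigma$, and $U(t)\to0$ as $t\to\infty$. The function $\phi(\tau)\triangleq\int_\tau^\infty F(t)\sin(t-\tau)\,dt$ solves $\phi''+\phi=F\not\equiv0$. We can therefore choose $\tau$ such that $U_1(\tau)\neq0$.

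Let $t_*$ be the last point of $\{\tau,\tau+\pi,\dots\}$ at which $|U_1|$ attains its maximum over this set. Put $\lambda_*\triangleq-1/U_1(t_*)$ and $D\triangleq1+\lambda_*U$. Let $\lambda$ lie between $0$ and $\lambda_*$, and let $t\geqslant t_*$. Then $1+\lambda U(t)=0$ forces $t\in\tau+\pi\mathbb Z$ and $|\lambda U_1(t)|=1$, hence $\lambda=\lambda_*$ and $t=t_*$. Also $\dot U_1(t_*)=0\neq\dot U_2(t_*)$. So $D$ has the stated properties.

We use \eqref{explicit} with $\lambda(+\infty)=(1-\delta)\lambda_*$. Then $\Pi(+\infty,t)=\delta+(1-\delta)D(t)$, which gives \eqref{burst}. For large $t$, uniformly in $\delta$,
$$\int_X^\infty|Z(x,t)|\,dx\leqslant2|\lambda_*|e^{-2\rho^0(t)}\leqslant\eta\,t^{-1/2},$$
by \eqref{decay}. In view of Lemma \ref{lem global}, any large $T_1\in2\pi\mathbb N$ is suitable.
\end{proof}

\begin{prop}\label{prop comb}
Let $h\in C_c^\infty((0,1))$. Take the datum \eqref{datum} at time $t_1=t_*$, with the profile of Lemma \ref{lem burst} and $\chi=\ii-\frac\pi2\sgn v$. If $\delta$ is small, then $\kappa$ small, and then $n$ large, this curve is embedded and the solution is $O(\eta)$-close at time $T_1$.
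\end{prop}
\begin{proof}
In the first two steps, implicit constants may depend on $h$, $G^0$, $D$ and $T_1$, but not on $\delta$, $\kappa$ or $n$. Constants $C_\delta$ may also depend on $\delta$. Write $\sigma\triangleq t-t_*$.

\step{The expected shape} By \eqref{burst},
\begin{equation}\label{strain}
e^{\rho^\infty}\asymp1+\frac\sigma\delta,\qquad|\dot G^\infty|\lesssim\frac1{\delta+\sigma}\cdot
\end{equation}
If $\mathcal N_j$ and $\mathcal E_j$ were absent from \eqref{PQ}, and if $g_j=G^\infty$, the datum $\chi\mathfrak h$ would evolve into $\chi(t)\mathfrak h$, where
$$\chi(t)\triangleq-\tfrac\pi2\sgn v+\int_{t_*}^t(\Sigma+2\dot\vartheta^\infty)e^{-2\rho^\infty}+\ii e^{-2\rho^\infty(t)}.$$
Let $r=|v|\sigma/\delta$. As $\delta\to0$, the function $e^{G^\infty-\ii\vartheta^0(t_*)}$ tends to $1+\ii r\sgn v$, locally in $C^1$ in the variable $r$. Recall that $\int_0^\infty2(1+r^2)^{-2}dr=\frac\pi2$. By \eqref{strain} and dominated convergence, $\chi(t)-\chi_0(r)\to0$ uniformly on $[t_*,T_1]$, with
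$$\chi_0(r)\triangleq-\sgn v\int_r^\infty\frac{2\,dr'}{(1+r'^2)^2}+\frac\ii{1+r^2}\cdot$$
In particular $\chi(T_1)\to0$.

The set $\{1+\chi_0(r)f:\ 0\leqslant r\leqslant\infty,\ f\in\R,\ |f|\leqslant\|h'\|_{L^\infty}\}$ is compact and avoids $(-\infty,0]$. By \eqref{chain} and \eqref{chord}, there are therefore $c_h>0$ and $M$, depending only on $h$, such that for small $\delta$ the first of the two bounds
\begin{equation}\label{boot2}
\sup_j\|V_j(t)-\chi(t)\mathfrak h\|_j\leqslant c_h,\qquad\sup_j\|g_j-G(x_j,\cdot)\|_{W^{1,1}(t_*,t)}\leqslant\delta^{1/2}
\end{equation}
implies that the curve is embedded and $M$-regular. Both quantities in \eqref{boot2} are $o(1)$ at $t=t_*$. We assume \eqref{boot2} on a subinterval of $[t_*,T_1]$ starting at $t_*$, and improve it.

\step{The bootstrap} For $j\leqslant3n/2$, both quantities are $o(1)$ by Lemma \ref{lem scheme} and \eqref{separation}. Let $j\geqslant3n/2$, so that $G(x_j,\cdot)=G^\infty$. Initially $\|V_j-\chi\mathfrak h\|_j\leqslant C_\delta B_j$.

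Set $\tilde Q\triangleq e^{2(\rho_j(t)-\rho_j(t_*))}Q_j$. The large strain disappears from its equation: \eqref{PQ} and Lemma \ref{lem eq}-(i) give $\|\partial_t\tilde Q\|_j\lesssim\|\tilde Q\|_j+C_\delta B_j$. Hence
\begin{equation}\label{Qt}
\|\tilde Q-\mathfrak h\|_j\lesssim\sigma\Lambda_j+C_\delta B_j,\qquad\|\mathcal N_j+\mathcal E_j\|_j\lesssim e^{-2\rho^\infty}\Lambda_j+C_\delta B_j.
\end{equation}
By \eqref{strain} and \eqref{boot2}, we have $e^{-2\rho_j}=e^{-2\rho^\infty}(1+O(\delta^{1/2}))$ and
$$\sigma e^{-2\rho^\infty}\lesssim\delta,\qquad\int(1+|\dot g_j|)e^{-2\rho^\infty}dt\lesssim1,\qquad\int(1+\sigma|\dot g_j|)e^{-2\rho^\infty}dt\lesssim\delta.$$
Inserting \eqref{Qt} into \eqref{PQ}, and integrating the equation for $P_j$, we find
\begin{equation}\label{Vchi}
\|V_j-\chi(t)\mathfrak h\|_j\lesssim\delta^{1/2}\Lambda_j+C_\delta B_j.
\end{equation}
At the mark $a_{j+1}$ the function $\mathfrak h$ vanishes, and the same bounds give $\|V_j(\cdot,a_{j+1})\|_{W^{1,1}}\lesssim\delta\Lambda_j+C_\delta B_j$. We sum over $j\geqslant3n/2$, using \eqref{chain} and \eqref{separation}. This yields $\|g_j-G^\infty\|_{W^{1,1}}\lesssim\delta+o(1)$. Both bounds in \eqref{boot2} are improved, so they hold up to $T_1$.

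\step{Closeness at time $T_1$} For $j\leqslant3n/2$ we apply Lemma \ref{lem scheme}-(iii). For $j\geqslant3n/2$, \eqref{Vchi} gives
\begin{equation}\label{tail}
|g(T_1)|_j+|W_j(T_1)|\leqslant C'\big(|\chi(T_1)|+\delta^{1/2}\big)\Lambda_j+C_\delta B_j,
\end{equation}
with $C'$ independent of $\delta$. For $\delta$ small and $n$ large, the sum of these terms is at most $\eta T_1^{-1/2}$. This proves \eqref{close} with $O(\eta)$ in place of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $h$ and $\mu$, apply Lemma \ref{lem burst} with $\mu'$ small in terms of $h$ and $\mu$. Fix $\delta$ and $\kappa$ as in Proposition \ref{prop comb}. Only $n$ remains free. By Propositions \ref{prop comb} and \ref{prop cascade}, the solution satisfies \eqref{casc1} on $[T_1,T_2]$, where $T_2\triangleq\nu^{-1/2}$. We reverse time about $T_2$ by means of \eqref{sym}, and set
$$T\triangleq T_2-t_*,\qquad T_0\triangleq T_1-t_*.$$
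Then $T\to\infty$ as $n\to\infty$.

Point (ii) follows from the last estimate of \eqref{casc1}, because $t-t_*\asymp t$ for $t\geqslant T_1$.

On $A_{2n}$, the factor $e^{c+\ii\Re\Theta}$ in \eqref{datum} equals $e^{\ii\vartheta^0(t_*)}+o(1)$. So the arc $z(t_*,[a_{2n+1},a_{2n}])$, translated and dilated by $1/a_{2n+1}$, is $\mu$-close in $C^1$ to $a\mapsto a+\chi h(a)$. This is point (iii).

It remains to prove (i), with $\alpha\triangleq\kappa_0/100$. At time $T_2$ we have $|\rho|_j\lesssim\eta$. Thus $|z(a)-z(b)|\gtrsim3^{-l}|a-b|/a_l$ whenever $[a,b]$ has leading index $l$. As a function of the longitude, $\vartheta$ therefore satisfies
$$[\vartheta]_{C^\alpha}\lesssim\sup_l\,3^{\alpha l}\sum_{j\geqslant l}|\vartheta|_j.$$
By \eqref{casc1}, Lemma \ref{lem scheme}-(i) and \eqref{tail}, with $C''$ independent of $n$,
$$\sum_{j\geqslant l}|\vartheta(T_2)|_j\leqslant C''\min\big(e^{-\kappa_0n/12},\,e^{-\kappa_0(l-2n)}\big).$$
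We use the first bound for $l\leqslant4n$ and the second for $l>4n$. It follows that $[\vartheta]_{C^\alpha}\to0$ as $n\to\infty$. The norm $\|\vartheta\|_{L^\infty}$ and the distance to the parallel also tend to $0$, by \eqref{casc1} and Lemma \ref{lem front}.

Finally, each other interface is flat at time $t_*$ and solves an equation of the form \eqref{front}--\eqref{standing}, in its own time unit. We apply Proposition \ref{prop period} to it repeatedly, with $\beta_j(t)=2\nu^42^{-j/400}e^{-2L_j(t)}$. By \eqref{area}, $\Delta L_j=O(\nu)$. Summing \eqref{return} over $O(\nu^{-1/2})$ periods, as for \eqref{improved}, gives $|\rho|_j\lesssim\nu^{1/2}$ and $|\vartheta|_j\lesssim\nu^42^{-j/400}$ up to time $T_2$. So these interfaces also converge to their parallels in $C^{1,\alpha}$. Taking $n$ large proves (i).

The geometry entered only through Lemma \ref{lem front}, so the proof covers the Rankine vortex as well.
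\end{proof}

\end{document}
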